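\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\F}{\mathbb{F}}

\title{Doubling the Depth in Wire Lower Bounds\\ for Circuits with Arbitrary Gates}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For depth-$d$ circuits with arbitrary gates, the strongest wire lower bound known for an explicit operator has been $\Omega(n\lambda_{d-1}(n))$, proved by Cherukhin in 2008. Here $\lambda_2\approx\log$, $\lambda_3\approx\log\log$, $\lambda_4\approx\log^*,\dots$ is the inverse Ackermann hierarchy. This bound is one level above what superconcentrators give. Drucker (CCC 2012) showed that the entropy criterion behind it cannot give more in any even depth $d\ge6$.

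We improve Cherukhin's bound in every depth $d\ge4$. Integer multiplication, polynomial multiplication and cyclic convolution need $\Omega(n\log n/\log\log n)$ wires in depth $4$, and $\Omega(n\lambda_{\lfloor d/2\rfloor+1}(n))$ wires in every fixed depth $d\ge5$. Thus each level of the hierarchy remains a lower bound up to about twice the depth known before. It also follows that multiplying with $O(n)$ wires takes depth $2\alpha(n)-O(1)$, where $\alpha(n)$ is the inverse Ackermann depth that suffices for encoding good codes. The proofs are elementary and unconditional.
\end{abstract}

\section{Introduction}

A circuit with many outputs has two tasks: it must compute, and it must move information from its inputs to its outputs. One can isolate the cost of the second task by making the first free. Gates may then compute any function of any number of arguments, and only the wires are counted. A lower bound in this model holds at once for circuits over every basis, including any mixture of modular and threshold gates.

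\begin{definition}[Circuits with arbitrary gates]\label{def:circuit}
A \emph{circuit} over a finite alphabet $\Sigma$ is a directed acyclic graph whose nodes are \emph{inputs}, which have no incoming edges, and \emph{gates}. Each gate computes an arbitrary $\Sigma$-valued function of its in-neighbors. The outputs are read from distinct designated gates. The edges are called \emph{wires}, and the \emph{depth} is the largest number of wires on a path.
\end{definition}

Almost all operators $f\colon\{0,1\}^n\to\{0,1\}^n$ need about $n^2$ wires~\cite{JS10}. For explicit operators, meaning those computable in polynomial time, the known bounds are far smaller and decay quickly with the depth. They are expressed by the functions
\[
\lambda_1(n)=\lfloor\sqrt n\rfloor,\qquad \lambda_2(n)=\lceil\log_2 n\rceil,\qquad \lambda_k=\lambda_{k-2}^*\quad(k\ge3),
\]
where $g^*(n)$ is the number of applications of $g$ needed to bring $n$ down to at most $1$. Thus $\lambda_3(n)=\Theta(\log\log n)$ and $\lambda_4(n)=\Theta(\log^*n)$. For each fixed $s\ge2$, the functions $\lambda_{2s}$ and $\lambda_{2s+1}$ have the same order of growth~\cite{RS03}.

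The classical approach, due to Valiant~\cite{Val76}, shows that the graph of the circuit is a superconcentrator or something similar. The work of Dolev, Dwork, Pippenger and Wigderson~\cite{DDPW83} and of Pudl\'ak~\cite{Pud94} then gives $\Omega(n\lambda_d(n))$ wires in depth $d$. Bounds of this order were proved for matrix multiplication by Raz and Shpilka~\cite{RS03}, and for encoding good codes by G\'al, Hansen, Kouck\'y, Pudl\'ak and Viola~\cite{GHKPV13}. For $d\ge3$ the approach can give no more, since superconcentrators of this size exist.

Cherukhin~\cite{Che08a,Che08b} gained one level. He proved that cyclic convolution needs $\Omega(n\lambda_{d-1}(n))$ wires in depth $d$. Jukna~\cite{Juk10,Juk12} recast the argument as a general entropy criterion. Drucker~\cite{Dru12} then constructed an operator that meets this criterion and has circuits with $O(n\lambda_{d-1}(n))$ wires, for $d=2,3$ and for all even $d\ge6$. This left the problem of proving a stronger bound, for any explicit operator, by some other method; see~\cite{Ko25} for a recent account. We solve this problem for every depth $d\ge4$.

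\subsection{Triangularity}

Our bounds use one property of multiplication. Suppose that the polynomials $x,x'$ first differ in degree $i$, and that $y,y'$ first differ in degree $p$. Then $(x-x')(y-y')$ has a nonzero coefficient in degree $i+p$. Hence output number $i+p$ distinguishes $y$ from $y'$ when the first factor is $x$, or else when it is $x'$. We call an operator with this property \emph{triangular} (Definition~\ref{def:tri}). What matters is that nothing is assumed about $x$ and $x'$ after their first difference.

\begin{theorem}[Main result]\label{thm:main}
There are absolute constants $\gamma>0$ and $n_0$ such that the following holds for all $n\ge n_0$ and all integers $s\ge1$. Consider a circuit over $\{0,1\}$ that multiplies two $n$-bit integers, or a circuit over a finite field $\F_q$ that computes the product of two polynomials of degree less than $n$ or the cyclic convolution of length $n$. Its number of wires is at least
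\begin{enumerate}
\item[(a)] $\gamma\, n\log n/\log\log n$, if its depth is at most $4$;
\item[(b)] $\gamma\, n\,\lambda_{2s+1}(n)$, if its depth is at most $4s+1$;
\item[(c)] $\gamma\, n\,\lambda_{2s+1}(\lambda_{2s+1}(n))$, if its depth is at most $4s+2$.
\end{enumerate}
In particular, it has $\Omega(n\lambda_{\lfloor d/2\rfloor+1}(n))$ wires in every fixed depth $d\ge5$.
\end{theorem}

The bound in (b) was previously known up to depth $2s+2$. The first few depths compare as follows, with constant factors omitted.
\begin{center}
\begin{tabular}{c|l|l}
Depth & Cherukhin~\cite{Che08b} & Theorem~\ref{thm:main}\\\hline
$4$ & $n\log\log n$ & $n\log n/\log\log n$\\
$5$ & $n\log^*n$ & $n\log\log n$\\
$6$ & $n\log^*n$ & $n\log\log\log\log n$\\
$7,8$ & $n\log^{**}n$ & $n\log^*n$\\
$9$ & $n\log^{***}n$ & $n\log^*n$
\end{tabular}
\end{center}

\paragraph*{Linearly many wires} Since $\gamma$ does not depend on $s$, the theorem also applies to growing depth. Let $\alpha(n)$ be the least odd $k$ with $\lambda_k(n)\le3$. Drucker and Li~\cite{DL24} encode good codes in depth $k\ge3$ with $O(n\lambda_k(n))$ wires, uniformly in $k$. So depth $\alpha(n)$ suffices to encode with $O(n)$ wires. We show in Corollary~\ref{cor:depth} that multiplication with $O(n)$ wires needs depth at least $2\alpha(n)-8$.

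\paragraph*{What remains open} We do not claim that these bounds are tight. They still decay along the inverse Ackermann hierarchy. In particular, we do not obtain $n^{1+\Omega(1)}$ wires in any depth $d\ge3$, or a superlinear bound in unrestricted depth.

\subsection{Related work}

\paragraph*{Other operators and other gates} Ko~\cite{Ko25} gives an $\Omega(n\log^{1/d}n)$ bound for arbitrary gates, but for a random linear operator, which is not explicit. There has also been recent progress for restricted gates. A theorem announced by OpenAI~\cite{Ope26} implies a superlinear bound for element distinctness in circuits of fan-in two; see the discussion in~\cite{BCK26}. Assuming a theorem from another OpenAI preprint, Tomar~\cite{Tom26} proves polynomially superlinear bounds for bounded-depth \emph{linear} circuits. Under a form of the exponential time hypothesis, he also obtains $\Omega(n\sqrt{\log n})$ for multiplication in ordinary Boolean circuits. These results do not cover arbitrary gates of unbounded fan-in, and we use none of them.

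\paragraph*{Earlier techniques} Our proof builds on several known ideas. Recovering $y$ from a few outputs, evaluated at many values of $x$, is Cherukhin's idea~\cite{Che08a,Che08b}. Finding two inputs that agree on a small separator is how lower bounds for codes are proved in~\cite{GHKPV13}. Lemma~\ref{lem:paths} is a variant of the path-counting lemma of Raz and Shpilka~\cite{RS03}, and follows the recursion of~\cite{DDPW83,Pud94}. We prove it in full, because we need to control its scale and to treat the two ends of the graph differently. Lemma~\ref{lem:two} follows the degree-class arguments for depth two in~\cite{RT00,GHKPV13}, together with the cell-sampling idea of~\cite{Sie04}. A connection between wire complexity and data structures appears in~\cite{Vio19}. The new step is Theorem~\ref{thm:trade}, which lets us apply such graph lemmas to the two halves of a circuit separately.

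\subsection{Technical overview and organization of the paper}

Cut a circuit for $f(x,y)$ at a middle layer, and regard the values in that layer as a memory. The lower half writes the memory and the upper half reads it. If there are few wires, then each half is too sparse to be a superconcentrator. This has a different consequence for each half.

In the upper half we find a set $J$ of $b$ outputs that is determined by $n/100$ memory cells and $b/100$ other gates. In the lower half we find many ways to change $x$ while changing only $b/100$ memory cells. Consider $N\approx n/(4b)$ such changes, each applied to the same $x$. The resulting values of $J$ have a short description: record the $n/100$ cells once, and then a small fraction of $b$ symbols for each change. If the changes begin at suitable positions, however, these values reveal $Nb/2$ symbols of $y$. This is a contradiction.

In these terms, Cherukhin's argument changes one symbol of $x$. Such a change affects few gates in the first layer, but it may affect every gate in the second. His cut therefore lies just above the inputs. We change many symbols of $x$, in a way that depends on both $x$ and $y$, so that the few gates that would spread the change keep their values. This moves the cut to the middle of the circuit. In exchange, we lose control over the form of the change. The chain rule for entropy shows that we can still choose where it \emph{begins}, and for a triangular operator this is enough.

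Section~\ref{sec:prelim} fixes notation. Section~\ref{sec:tri} defines triangular operators and states the two technical theorems, which are proved in Section~\ref{sec:proof}. Section~\ref{sec:app} applies them to multiplication.

\section{Preliminaries}\label{sec:prelim}

\paragraph*{Notation} We write $\lg$ for $\log_2$, $[a,b)$ for the set of integers $i$ with $a\le i<b$, and $g^{(u)}$ for the $u$-fold iterate of $g$. Strings are indexed from $0$. Two strings \emph{first differ at} $i$ if they differ at index $i$ and agree at all smaller indices. The alphabet $\Sigma$ has $q\ge2$ letters. Shannon entropy $H(\cdot)$ is taken to base $q$. We use only its chain rule and the fact that a variable with at most $q^\ell$ values has entropy at most $\ell$.

\subsection{The inverse Ackermann hierarchy}

It is convenient to work with the inverses of the functions $\lambda_{2s+1}$. For integers $t\ge1$ define
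\[
A_0(t)=t^2,\qquad A_s(t)=A_{s-1}^{(t-1)}(2)\quad(s\ge1).
\]

\begin{proposition}\label{prop:A}
Let $t\ge1$ and $s,u,n\ge0$ be integers.
\begin{enumerate}
\item[(a)] $A_s$ is strictly increasing, and $A_s(t)\ge t^2$.
\item[(b)] If $s\ge1$, then $A_{s-1}^{(u)}(A_s(t))=A_s(t+u)$ and $A_s(t)^2\le A_s(t+1)$.
\item[(c)] $\lambda_{2s+1}(n)\ge t$ if and only if $n\ge A_s(t)$.
\end{enumerate}
\end{proposition}
\begin{proof}
We use induction on $s$; the case $s=0$ is clear. The identity in (b) holds by definition. It gives $A_s(t+1)=A_{s-1}(A_s(t))\ge A_s(t)^2$. Since $A_s(1)=2$, the function $A_s$ is strictly increasing and $A_s(t)\ge2^{2^{t-1}}\ge t^2$. For (c), the function $g=\lambda_{2s-1}$ maps $\{0,1\}$ into itself. So $g^*(n)\ge t$ if and only if $g^{(t-1)}(n)\ge2$. By induction, this holds if and only if $n\ge A_{s-1}^{(t-1)}(2)$.
\end{proof}

We use these facts without further comment.

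\subsection{Layered graphs and circuits}\label{sec:layer}

A \emph{layered graph} of depth $k$ has vertex layers $U_0,\dots,U_k$, and each edge goes from some $U_{l-1}$ to $U_l$. A \emph{full path} goes from $U_0$ to $U_k$. The \emph{load} of the graph is the largest number of edges between two consecutive layers. A circuit is \emph{layered} if its graph has layers $V_0,\dots,V_d$, where $V_0$ is the set of inputs and $V_d$ is the set of outputs.

From here through Section~\ref{sec:proof}, inputs take values in $\Sigma$, but each gate may take up to $q^2$ values. This only strengthens the model, and it is useful for integer multiplication.

A circuit with $W$ wires and depth at most $d$ can be made layered, with depth $d$ and load at most $2W$. To do so, replace each output by a fresh copy with the same in-neighbors, and put these copies in $V_d$. Among the other gates, absorb the constant ones into their successors and delete those that do not lead to an output. Put each remaining gate in $V_l$, where $l\in[1,d)$ is the length of the longest path ending at it. Finally, subdivide each wire that skips layers, using identity gates.

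We will use the following observation twice.
\begin{quote}
$(*)$ If a node has different values on two inputs, then it is the end of a path from $V_0$ on which every node has different values on these two inputs.
\end{quote}
Indeed, a gate can change only if one of its in-neighbors does.

\section{Triangular operators}\label{sec:tri}

We need one definition for operators and one for graphs.

\begin{definition}[Triangular operators]\label{def:tri}
Let $f=(f_j)_{j\in[n,2n)}$ be an operator with inputs $x\in\Sigma^n$ and $y\in\Sigma^{2n}$. It is \emph{triangular of length $n$} if, whenever $x,x'$ first differ at $i$, and $y,y'$ first differ at $p$, and $j=i+p$ lies in $[n,2n)$, we have
\[
f_j(x,y)\ne f_j(x,y')\qquad\text{or}\qquad f_j(x',y)\ne f_j(x',y').
\]
\end{definition}

No output of a triangular operator is constant, so a circuit for it has at least $n$ wires.

\begin{definition}[Shielded sets]\label{def:shield}
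Consider a layered graph with layers $U_0,\dots,U_k$. A nonempty set $I\subseteq U_0$ is \emph{$K$-shielded} if $|I|\le K$ and there are a vertex set $S$ and a set $B\subseteq U_k$ with
\[
|S|\le|I|/100,\qquad |B|\le K,
\]
such that every full path starting in $I$ meets $S$ or ends in $B$. We call $S$ the \emph{separator} and $B$ the \emph{boundary} of $I$. A \emph{$K$-shielded cover} is a family of disjoint $K$-shielded sets whose union has at least $3|U_0|/4$ vertices.
\end{definition}

Let $V_0,\dots,V_d$ be a layered circuit for a triangular operator of length $n$, and let $0<c<d$. Cutting at layer $c$ gives two layered graphs. The \emph{lower graph} has as its layers the $x$-inputs followed by $V_1,\dots,V_c$. The \emph{upper graph} has layers $V_d,V_{d-1},\dots,V_c$, with the wires reversed. Each has $n$ vertices in its first layer, which we identify with $[0,n)$ and $[n,2n)$, respectively. Both have $V_c$ as their last layer.

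\subsection{Wire lower bounds for triangular operators}

The first theorem says that the two halves cannot both be well shielded. It makes no assumption on the depth or on the number of wires.

\begin{theorem}[Trade-off between the two halves]\label{thm:trade}
Cut a layered circuit for a triangular operator of length $n$ at any inner layer. Suppose that the upper graph has an $(n/100)$-shielded set $J$ with $|J|\ge100\lg n$. Then the lower graph has no $(|J|/100)$-shielded cover.
\end{theorem}

\begin{theorem}[Wire lower bounds]\label{thm:wires}
Let a circuit of depth at most $d$ with $W$ wires compute a triangular operator of length $n\ge4$, and let $s\ge1$. Then, with absolute implied constants,
\begin{enumerate}
\item[(a)] $W=\Omega(n\lg n/\lg\lg n)$ if $d=4$;
\item[(b)] $W=\Omega(n\lambda_{2s+1}(n))$ if $d=4s+1$;
\item[(c)] $W=\Omega(n\lambda_{2s+1}(\lambda_{2s+1}(n)))$ if $d=4s+2$.
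\end{enumerate}
\end{theorem}

\section{Proof of the wire lower bounds}\label{sec:proof}

\subsection{Collisions with a prescribed first difference}

A function with a short output has collisions. We need the stronger fact that a typical string has collisions beginning at most of its positions.

\begin{lemma}\label{lem:move}
Let $I$ be a finite set of integers, and let $\phi$ be a function on $\Sigma^I$ with at most $q^\ell$ values. Call $i\in I$ \emph{movable} at $u\in\Sigma^I$ if some $u'$ with $\phi(u')=\phi(u)$ first differs from $u$ at $i$. For a uniformly random $X\in\Sigma^I$, the expected number of indices movable at $X$ is at least $|I|-\ell$.
\end{lemma}
\begin{proof}
Write $X_{<i}$ for the symbols of $X$ at indices below $i$. The index $i$ is movable at $X$ exactly when at least two values of $X_i$ are consistent with the pair $(X_{<i},\phi(X))$. Given this pair, $X_i$ thus has entropy $0$ if $i$ is not movable, and at most $1$ otherwise. By the chain rule,
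\[
|I|-\ell\le H(X\mid\phi(X))=\sum_{i\in I}H(X_i\mid X_{<i},\phi(X))\le\sum_{i\in I}\Pr[i\text{ is movable at }X].\qedhere
\]
\end{proof}

The next lemma selects the positions that we will use.

\begin{lemma}\label{lem:cover}
Let $M\subseteq[0,n)$ have at least $n/2$ elements, let $J\subseteq[n,2n)$ have $b\ge1$ elements, and put $N=\lfloor n/(4b)\rfloor$. There are $i_1,\dots,i_N\in M$ such that the set $Q=\bigcup_{t}(J-i_t)\subseteq[0,2n)$ has at least $Nb/2$ elements.
\end{lemma}
\begin{proof}
Choose the indices one at a time. The union $Q'$ of the translates chosen so far has at most $Nb\le n/4$ elements. Each pair $(j,p)\in J\times Q'$ satisfies $j-i=p$ for at most one $i$, so $\sum_{i\in M}|(J-i)\cap Q'|\le bn/4$. Hence some $i\in M$ has $|(J-i)\cap Q'|\le b/2$, and choosing it adds at least $b/2$ elements.
\end{proof}

\subsection{Proof of the trade-off}

\begin{proof}[Proof of Theorem~\ref{thm:trade}]
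Let the cut be at layer $c$. Put $b=|J|$, and let $S^*$ and $B^*\subseteq V_c$ be the separator and boundary of $J$. Thus
\[
100\lg n\le b\le n/100,\qquad|S^*|\le b/100,\qquad|B^*|\le n/100.
\]
By $(*)$, two inputs that give the same values on $S^*\cup B^*$ give the same outputs on $J$. Suppose for a contradiction that the lower graph has a $(b/100)$-shielded cover. For a member $I$ of the cover, write $S_I$ and $B_I$ for its separator and boundary.

\emph{Step 1: changes of $x$ that affect few nodes of $V_c$.}
Let $I$ be a member of the cover. Call $i\in I$ \emph{movable at $(x,y)$} if there is a \emph{witness} $x'\in\Sigma^n$ such that
\begin{itemize}
\item $x'$ agrees with $x$ outside $I$, and first differs from $x$ at $i$; and
\item every node of $S_I$ has the same value on $(x',y)$ as on $(x,y)$.
\end{itemize}
For a witness $x'$, a path of nodes that differ on $(x,y)$ and $(x',y)$ can start only in $I$, and it avoids $S_I$. So $(*)$ shows that
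\begin{equation}\label{eq:local}
\text{the inputs $(x,y)$ and $(x',y)$ give the same values on $V_c\setminus B_I$.}
\end{equation}

Fix $y$ and the symbols of $x$ outside $I$. The values on $S_I$ are then a function of the symbols of $x$ in $I$, and this function has at most $q^{2|S_I|}\le q^{|I|/50}$ values. Apply Lemma~\ref{lem:move}, average over the fixed symbols, and sum over the cover. For uniformly random $(x,y)$, the expected number of movable indices is at least $0.98\cdot3n/4=0.735n$.

Now fix an $x$ for which the expectation over $y$ is at least $0.735n$. Let $\mathcal Y$ be the set of those $y$ for which at least $n/2$ indices are movable at $(x,y)$. If $\mathcal Y$ has density $\pi$, then $0.735\le\pi+(1-\pi)/2$. So $\pi\ge0.47>q^{-2}$, and
\begin{equation}\label{eq:many}
|\mathcal Y|\ge q^{2n-2}.
\end{equation}

\emph{Step 2: a short record of $y$.}
Put $N=\lfloor n/(4b)\rfloor$. Since $1\le b\le n/100$, we have $Nb\ge n/5\ge20$. For each $y\in\mathcal Y$, use Lemma~\ref{lem:cover} to choose movable indices $i_1,\dots,i_N$ such that $Q=\bigcup_t(J-i_t)$ has at least $Nb/2$ elements. Let $I_t$ be the member of the cover that contains $i_t$, and choose a witness $x^t$ for $i_t$. Put $x^0=x$.

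The \emph{record} of $y$ has six parts. The right column bounds the base-$q$ logarithm of the number of choices for each part, given the earlier parts.
\begin{center}
\begin{tabular}{rll}
1.& the indices $i_1,\dots,i_N$ & $N\lg n\le Nb/100$\\
2.& the symbols of $x^t$ in $I_t$, for $1\le t\le N$ & $Nb/100$\\
3.& the values of $B_{I_t}$ on $(x^t,y)$, for $1\le t\le N$ & $2Nb/100$\\
4.& the values of $B^*$ on $(x,y)$ & $2n/100\le10Nb/100$\\
5.& the values of $S^*$ on $(x^t,y)$, for $0\le t\le N$ & $2(N+1)b/100\le4Nb/100$\\
6.& the symbols of $y$ outside $Q$ & $2n-Nb/2$
\end{tabular}
\end{center}
Part 1 determines $Q$ and the sets $I_t$. Hence there are at most $q^{2n-0.32Nb}<q^{2n-2}$ records. By \eqref{eq:many}, two distinct strings $y,y'\in\mathcal Y$ have the same record.

\emph{Step 3: the contradiction.}
By parts 1 and 2, the strings $y$ and $y'$ have the same indices $i_t$ and the same witnesses $x^t$. We claim that for each $0\le t\le N$, the inputs $(x^t,y)$ and $(x^t,y')$ give the same values on $B^*$. For $t=0$ this is part 4. Let $t\ge1$. On $B^*\cap B_{I_t}$ the values agree by part 3. On $B^*\setminus B_{I_t}$ they equal the values on $(x,y)$ and $(x,y')$, respectively, by \eqref{eq:local}, and these agree by part 4. This proves the claim. The values on $S^*$ agree by part 5, and therefore
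\begin{equation}\label{eq:same}
f_j(x^t,y)=f_j(x^t,y')\qquad\text{for all }j\in J\text{ and }0\le t\le N.
\end{equation}

Let $y$ and $y'$ first differ at $p$. By part 6 we have $p\in Q$, so $j=i_t+p$ lies in $J$ for some $t\ge1$. The strings $x^0$ and $x^t$ first differ at $i_t$. Thus \eqref{eq:same} contradicts triangularity.
\end{proof}

\subsection{Shielded sets in sparse graphs}

It remains to find shielded sets. The following lemma removes a few vertices so that few full paths survive. When the depth is even, it removes especially few vertices from the last layer. We need this for the lower graph.

\begin{lemma}\label{lem:paths}
Let $k\ge1$ and $s=\lfloor k/2\rfloor$. Let $m>0$ be real, and let $w$ and $D\ge\max\{w,25\}$ be positive integers. In every layered graph of depth $k$ and load at most $wm$, there are sets $Z\subseteq U_0$ and $Z'\subseteq U_k$, a vertex set $S$, and an integer $r\ge D$ such that
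\begin{enumerate}
\item[(i)] $|Z|,|Z'|\le m$, and $|Z'|\le m/D$ if $k$ is even;
\item[(ii)] $|S|\le m/r^2$;
\item[(iii)] at most $mr$ full paths avoid $Z\cup Z'\cup S$;
\item[(iv)] $r\le A_s(25D)$, and $r\le A_{s-1}^{(24w)}(D)$ if $k\ge2$.
\end{enumerate}
\end{lemma}
\begin{proof}
We use induction on $k$. For $k=1$, take $r=D$ and let all three sets be empty.

Let $k\ge2$. The \emph{core} is the graph on the layers $U_1,\dots,U_{2s}$, and it has depth $2s-1$. The other edges are \emph{outer}. They are the edges leaving $U_0$ and, if $k$ is odd, those entering $U_k$. There are at most $2wm$ outer edges, and each has exactly one end in the core. Let $\delta(v)$ be the number of outer edges at a core vertex $v$.

Put $D_t=A_{s-1}^{(6t)}(D)$ for $0\le t\le4w$. The $4w$ ranges $(D_t,D_{t+1}]$ are disjoint, so for some $t<4w$,
\begin{equation}\label{eq:gap}
\sum_{v:\ D_t<\delta(v)\le D_{t+1}}\delta(v)\le m/2.
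\end{equation}
Call a core vertex $v$ \emph{light} if $\delta(v)\le D_t$, \emph{heavy} if $\delta(v)>D_{t+1}$, and \emph{medium} otherwise.

Apply the induction hypothesis to the core, with the parameters $m,w,D$ replaced by
\[
m_0=\frac{m}{2D_t^2},\qquad 2D_t^2w,\qquad D_t^4.
\]
This is allowed because $D_t^2\ge25w$. We obtain sets $Z_0\subseteq U_1$, $Z_0'\subseteq U_{2s}$ and $S_0$, and an integer $r$ with
\[
D_t^4\le r\le A_{s-1}(25D_t^4)\le A_{s-1}(D_t^8)\le A_{s-1}^{(4)}(D_t).
\]
It follows that
\[
r^4\le D_{t+1}\le A_{s-1}^{(24w)}(D)\le A_{s-1}^{(24w)}(A_s(D))=A_s(D+24w)\le A_s(25D),
\]
which proves (iv).

Let $S$ consist of $S_0$ and the heavy vertices. There are at most $2wm/D_{t+1}\le2wm/r^4\le m/(2r^2)$ heavy vertices, and $|S_0|\le m_0/r^2\le m/(2r^2)$. This proves (ii).

Let $Z$ consist of the vertices of $U_0$ that are adjacent to a medium vertex or to a light vertex of $Z_0$. By \eqref{eq:gap}, $|Z|\le m/2+D_tm_0\le m$. If $k$ is odd, define $Z'\subseteq U_k$ from $Z_0'$ in the same way. If $k$ is even, put $Z'=Z_0'$, so that $|Z'|\le m_0\le m/D$. This proves (i).

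Finally, take a full path that avoids $Z\cup Z'\cup S$, and consider its part in the core. The first vertex of this part is not heavy, by the choice of $S$. By the choice of $Z$, it is therefore light and outside $Z_0$. If $k$ is odd, the last vertex of this part is light and outside $Z_0'$ for the same reason. If $k$ is even, the last vertex is outside $Z'=Z_0'$ and ends the whole path. By induction there are at most $m_0r$ such core paths, and each extends to at most $D_t^2$ full paths. This proves (iii).
\end{proof}

\begin{lemma}\label{lem:convert}
In Lemma~\ref{lem:paths}, suppose that $|U_0|=n$, $m\le n/200$ and $r^2\le n$. Then the graph has a $(|Z'|+n/r)$-shielded cover by sets of size $a=\lceil n/r^2\rceil$.
\end{lemma}
\begin{proof}
Say that a full path \emph{survives} if it avoids $Z\cup Z'\cup S$. Discard from $U_0$ the vertices of $Z$ and the vertices that start more than $r/2$ surviving paths. This discards at most $3m$ vertices. Split the rest into sets of size $a$, leaving fewer than $a\le2n/r^2\le2n/625$ vertices over. These sets cover at least $3n/4$ vertices.

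For each such set $I$, use $S$ as the separator; indeed $|S|\le m/r^2\le a/100$. Let the boundary consist of $Z'$ and the ends of the surviving paths from $I$. Its size is at most $|Z'|+ar/2\le|Z'|+n/r$. Also $|I|=a\le n/r$.
\end{proof}

In depth two we can do better by giving each set its own separator.

\begin{lemma}\label{lem:two}
Let $w\ge1$ and $\rho\ge100w$ be integers, put $t=\lceil\sqrt{10w}\,\rceil$, and let $n\ge\rho^{8t}$. Every layered graph of depth $2$ with $|U_0|=n$ and load at most $wn$ has an $(n/\rho)$-shielded cover by sets of size at least $n/\rho^{8t}$.
\end{lemma}
\begin{proof}
For $l\in[t,2t)$, let $L_l$ be the set of vertices of $U_1$ with out-degree in $(\rho^{4l},\rho^{4l+4}]$. One of these $t$ disjoint sets, say $L=L_l$, receives at most $wn/t\le tn/10$ edges. Put $\Delta=\rho^{4l}$, so that $\rho^{4t}\le\Delta$ and $\Delta\rho^4\le\rho^{8t}\le n$. Call a vertex of $U_0$ \emph{good} if it has at most $t$ neighbors in $L$ and at most $10w$ neighbors in total. At least $4n/5$ vertices are good.

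We have $|L|\le wn/\Delta$. Split $L$ into $\rho^4$ groups, some possibly empty, each of size at most $2wn/(\Delta\rho^4)$. To each good vertex assign a \emph{type}, which is a $t$-tuple of groups whose union contains all its neighbors in $L$. There are at most $\rho^{4t}\le\Delta$ types. Put
\[
a=\lceil n/(\Delta\rho^2)\rceil,\qquad\text{so that}\qquad n/\rho^{8t}\le a\le2n/(\Delta\rho^2)\le n/\rho.
\]
Split the good vertices of each type into sets of size $a$. Fewer than $a\Delta\le2n/\rho^2\le n/20$ vertices are left over, so the sets cover at least $3n/4$ vertices.

Let $I$ be one of these sets. Its separator $S$ consists of the groups in its type and all vertices of $U_1$ with out-degree above $\Delta\rho^4$. Since $t\le4w$,
\[
|S|\le\frac{(2t+1)wn}{\Delta\rho^4}\le\frac{9w^2a}{\rho^2}\le\frac a{100}.
\]
Every neighbor of $I$ outside $S$ has out-degree at most $\Delta$. So the full paths from $I$ that avoid $S$ have at most $10wa\Delta\le20wn/\rho^2\le n/\rho$ ends. These ends form the boundary.
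\end{proof}

\subsection{Proof of the main technical result}

\begin{proof}[Proof of Theorem~\ref{thm:wires}]
By Section~\ref{sec:layer}, we may pass to a layered circuit of depth $d$ and load at most $2W$. Recall that $W\ge n$.

\emph{Part (a).} Cut at layer $2$, and put
\[
w=\lceil2W/n\rceil,\qquad t=\lceil\sqrt{10w}\,\rceil,\qquad\rho_1=100w,\qquad\rho_2=\rho_1^{8t+1}.
\]
Suppose that $n\ge\rho_2^{8t}$. Lemma~\ref{lem:two} with $\rho=\rho_1$ gives an $(n/100)$-shielded set $J$ in the upper graph with
\[
|J|\ge n/\rho_1^{8t}\ge100n/\rho_2\ge100\sqrt n\ge100\lg n.
\]
With $\rho=\rho_2$, it gives an $(n/\rho_2)$-shielded cover of the lower graph. Since $n/\rho_2\le|J|/100$, this contradicts Theorem~\ref{thm:trade}. Hence
\[
\lg n<8t(8t+1)\lg(100w)=O(w\lg(100w)).
\]
So $w=\Omega(\lg n/\lg\lg n)$, and (a) follows from $w\le3W/n$.

\emph{Parts (b) and (c).} Cut at layer $d-(2s+1)$. Put $m=n/200$ and $w=\lceil400W/n\rceil$. Then the load is at most $wm$, and $400\le w\le401W/n$. The upper graph has depth $2s+1$. Apply Lemma~\ref{lem:paths} to it with $D=w$. The resulting integer $r_1$ satisfies
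\[
w\le r_1\le A_s(25w).
\]

Next apply Lemma~\ref{lem:paths} to the lower graph. Let $r_2$ be the resulting integer, and let $Z_2'$ be the resulting subset of the last layer. The parameters are as follows.
\begin{itemize}
\item In part (b), the lower graph has even depth $2s$. Use $m$, $w$ and $D=r_1^4\le A_s(25w+2)$. Then
\[
r_2\le A_{s-1}^{(24w)}\bigl(A_s(25w+2)\bigr)=A_s(49w+2).
\]
\item In part (c), the lower graph has depth $2s+1$. Use $m/r_1^4$ in place of $m$, and $wr_1^4$ in place of both $w$ and $D$. Then $r_2\le A_s(25wr_1^4)$.
\end{itemize}
In both cases $r_2\ge r_1^4$ and $|Z_2'|\le m/r_1^4$.

We claim that $n<r_2^2$. Suppose not. Then $n\ge r_1^8\ge400^8$, and Lemma~\ref{lem:convert} applies to both graphs. Since $m+n/r_1\le n/100$, the upper graph has an $(n/100)$-shielded set $J$ with
\[
|J|\ge n/r_1^2\ge n^{3/4}\ge100\lg n.
\]
The lower graph has a $K$-shielded cover with
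\[
K=|Z_2'|+n/r_2\le2n/r_1^4\le2|J|/r_1^2\le|J|/100.
\]
This contradicts Theorem~\ref{thm:trade} and proves the claim.

In part (b), the claim gives $n<A_s(49w+3)$. Hence $\lambda_{2s+1}(n)<49w+3=O(W/n)$. In part (c), it gives
\[
n<A_s(25wr_1^4+1)\le A_s(r_1^8)\le A_s\bigl(A_s(25w+3)\bigr).
\]
Hence $\lambda_{2s+1}(\lambda_{2s+1}(n))<25w+3=O(W/n)$.
\end{proof}

\section{Wire lower bounds for multiplication}\label{sec:app}

We now show that each operator in Theorem~\ref{thm:main} contains a triangular operator of length $\nu=\lfloor n/4\rfloor$. Fixing inputs to constants and ignoring outputs increase neither the depth nor the number of wires.

\subsection{Polynomial multiplication and cyclic convolution}

\begin{proposition}\label{prop:poly}
Identify $x\in\F_q^{\nu}$ and $y\in\F_q^{2\nu}$ with the polynomials $\sum_ix_iT^i$ and $\sum_py_pT^p$. For $j\in[\nu,2\nu)$, let $f_j(x,y)$ be the coefficient of $T^j$ in $xy$. Then $f$ is triangular.
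\end{proposition}
\begin{proof}
Let $x,x'$ first differ at $i$, let $y,y'$ first differ at $p$, and let $j=i+p\in[\nu,2\nu)$. The quantity
\[
\bigl(f_j(x,y)-f_j(x,y')\bigr)-\bigl(f_j(x',y)-f_j(x',y')\bigr)
\]
is the coefficient of $T^j$ in $(x-x')(y-y')$. This coefficient is $(x_i-x_i')(y_p-y_p')\ne0$.
\end{proof}

A circuit that multiplies polynomials of degree less than $n$ computes $f$ once the unused inputs are set to zero. So does a circuit for cyclic convolution of length $n$, because $xy$ has degree less than $3\nu\le n$ and is unchanged by reduction modulo $T^n-1$.

\subsection{Integer multiplication}

For integers we must allow for carries. It is enough to spread out the input bits and to read the product in base four.

\begin{proposition}\label{prop:int}
For $x\in\{0,1\}^{\nu}$ and $y\in\{0,1\}^{2\nu}$, put $\hat x=\sum_ix_i4^i$ and $\hat y=2\sum_py_p4^p$. For $j\in[\nu,2\nu)$, let $f_j(x,y)=\lfloor\hat x\hat y/4^j\rfloor\bmod4$. Then $f$ is triangular.
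\end{proposition}
\begin{proof}
Take $x,x',y,y'$ and $j=i+p$ as before. Then $\hat x-\hat x'$ is an odd multiple of $4^i$, and $\hat y-\hat y'$ is an odd multiple of $2\cdot4^p$. Hence
\begin{equation}\label{eq:half}
(\hat x-\hat x')(\hat y-\hat y')\equiv2\cdot4^j\pmod{4^{j+1}}.
\end{equation}
If $f_j(x,y)=f_j(x,y')$, then $\hat x\hat y-\hat x\hat y'$ is congruent modulo $4^{j+1}$ to an integer $e$ with $|e|<4^j$. If also $f_j(x',y)=f_j(x',y')$, then $\hat x'\hat y-\hat x'\hat y'$ is congruent to an integer $e'$ with $|e'|<4^j$. The left side of \eqref{eq:half} is then congruent to $e-e'$. This is impossible, since $|e-e'|<2\cdot4^j$.
\end{proof}

Both $\hat x$ and $\hat y$ have at most $4\nu\le n$ bits, and each of these bits is zero or a symbol of $x$ or $y$. So a circuit with $W$ wires for $n$-bit multiplication computes the two bits of each $f_j$. For each $j$, add a four-valued gate that reads the in-neighbors of those two output gates and computes $f_j$. The resulting circuit computes $f$ with at most $2W$ wires and no greater depth. Its gates take at most $q^2=4$ values, as Section~\ref{sec:layer} permits.

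\begin{proof}[Proof of Theorem~\ref{thm:main}]
In each case we have a circuit with at most $2W$ wires for a triangular operator of length $\nu$. Theorem~\ref{thm:wires} gives (a)--(c) with $\nu$ in place of $n$. In (a), passing to $n$ costs only a constant factor.

For (b) and (c), write $\lambda=\lambda_{2s+1}$ and $t=\lambda(\nu)$. For $\nu\ge4$ we have
\[
n<4(\nu+1)\le A_s(t+1)^2\le A_s(t+2),
\]
so $\lambda(n)\le\lambda(\nu)+1$. Since $A_s$ is strictly increasing, also $\lambda(\lambda(n))\le\lambda(\lambda(\nu))+1$. These additive losses are absorbed by the bound $2W\ge\nu$.

For the last assertion, apply (b) with $s=\lceil(d-1)/4\rceil$. If $d=5$, then $\lfloor d/2\rfloor+1=2s+1$. If $d\ge6$, then $s\ge2$ and $\lfloor d/2\rfloor+1\in\{2s,2s+1\}$, and these two indices give functions of the same order.
\end{proof}

\subsection{The depth of circuits with linearly many wires}

\begin{corollary}\label{cor:depth}
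For every constant $C$ and all sufficiently large $n$, a circuit with at most $Cn$ wires for any of the operators in Theorem~\ref{thm:main} has depth at least $2\alpha(n)-8$.
\end{corollary}
\begin{proof}
Let $d$ be the depth, and let $s\ge1$ be least with $d\le4s+1$. By Theorem~\ref{thm:main}(b), $n<A_s(C')$ for an integer $C'\ge2$ that depends only on $C$. For large $n$ this forces $s\ge C'$. In particular $s\ge2$, so $d\ge4s-2$.

Since $A_l(2)=4$ for every $l$, we have $A_{l+1}(3)=A_l(4)>A_l(3)$. Therefore $A_{s+1}(3)\ge s\ge C'$, and
\[
A_{s+1}(4)=A_s\bigl(A_{s+1}(3)\bigr)\ge A_s(C')>n.
\]
Thus $\lambda_{2s+3}(n)\le3$, which gives $\alpha(n)\le2s+3\le d/2+4$.
\end{proof}

\end{document}
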